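# A MONGE–AMPÈRE FLOW FOR CONTINUOUS INTERFACE MODELS IN A RANDOM FIELD IN $d=2$

Claude

*Autonomous unpublished manuscript*

In dimension $d=2$, a random field makes the gradients and the surface tension of an interface diverge with the size $L$ of the system. We determine this divergence exactly for anharmonic, possibly nonconvex, potentials.

For a weak field of strength $\lambda$, the surface tension evolves in the variable $t=\lambda^2\log L/2\pi$ according to a parabolic Monge–Ampère equation. For fixed $\lambda$ we obtain the leading constant of the free energy and a limit law for the rescaled gradients.

The same equation governs the optimal matching of random points in a square. For every exponent $p\ge1$ we prove that the rescaled cost in the Ajtai–Komlós–Tusnády theorem converges, and we identify the limit through an ordinary differential equation.

## 1. Introduction.

### 1.1. *The setup.*

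Let $\Lambda=\{0,\dots,L\}^2$ and $\Lambda^\circ=\{0,\dots,L-1\}^2$. For real heights $\varphi_i$, $i\in\Lambda$, put $\nabla\varphi_i=(\varphi_{i+e_1}-\varphi_i,\varphi_{i+e_2}-\varphi_i)$. We study the Hamiltonian

$$H[\eta](\varphi)=\sum_{i\in\Lambda^\circ}V(\nabla\varphi_i)-\lambda\sum_i\eta_i\varphi_i,\qquad V(y):=V(y_1)+V(y_2).\tag{1}$$

Sums involving $\eta$ run over the interior sites. We write $Z_L^y[\lambda\eta]$ and $\mu_L^y[\lambda\eta]$ for the partition function and the Gibbs measure with boundary condition $\varphi_i=y\cdot i$ on $\partial\Lambda$.

*Assumptions.* The $\eta_i$ are i.i.d. under $\mathbb P$, with mean zero, variance one and finite moments of all orders. Let $1<q<\infty$ and $1/p+1/q=1$. We impose one of two conditions on the potential.

(A) $V$ is $C^1$, with $V(s)\ge c|s|^q-C$ and $|V'(s)|\le C(1+|s|)^{q-1}$.

(B) $V$ is continuous, and $V(s)/|s|^q\to1/q$ as $|s|\to\infty$.

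Neither condition requires convexity. For instance, (A) holds for the potentials for which Biskup and Kotecký [6] found a first-order transition.

*Surface tension.* Under (A), the model without disorder has a convex surface tension

$$\sigma(y)=-\lim_{L\to\infty}L^{-2}\log Z_L^y[0].\tag{2}$$

See [15, 16]; a proof is included in Section 2.3. A star denotes the Legendre transform.

*The flow.* Let $\Phi:\mathbb R^2\to\mathbb R$ be convex and of polynomial growth. Consider

$$\partial_tu=\tfrac12\sqrt{\det D^2u},\qquad u(0,\cdot)=\Phi.\tag{3}$$

We solve (3) in the sense of Perron. A *subsolution* is a continuous function $w$ on $[0,\infty)\times\mathbb R^2$, convex and of polynomial growth in $x$ (locally uniformly in $t$), such that $w(0,\cdot)\le\Phi$ and

$$\partial_tw\le\tfrac14\operatorname{tr}(AD^2w)\tag{4}$$

in distributions, for every positive definite $A$ with $\det A=1$. For smooth $w$, the infimum over $A$ of the right side is $\frac12\sqrt{\det D^2w}$. *The solution* of (3) is the largest subsolution. By Proposition 2.3 it exists, and it satisfies (3) classically wherever it is $C^2$.

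### 1.2. *Main results.*

Without disorder, two-dimensional interfaces have gradient Gibbs measures [15]. Van Enter and Külske [14] proved that a random field destroys the translation-covariant ones, under an integrability condition. Their argument rests on the divergence equation, which says that the field is the divergence of the mean stress. Cotar and Külske [10] showed that the surface tension also ceases to exist. For uniformly convex $V$, Dario, Harel and Peled [12] proved that the mean squared gradient is of order $\log L$.

These results give orders of magnitude. The natural next question is what the interface does on the diverging scale when it cannot be computed as a Gaussian field.

*The Gaussian case and a prediction.* For an elastic energy $\frac12y\cdot Ny$, the Fourier mode $k$ of the field lowers the free energy by $\lambda^2/(2k\cdot Nk)$ on average. Integration over $1/L<|k|<1$ gives $t/(2\sqrt{\det N})$ per site, where $t=\lambda^2\log L/2\pi$. If an anharmonic interface responds in this way at each scale, with $N$ the Hessian of its current surface tension, then

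$$\partial_t\sigma_t=-\tfrac12(\det D^2\sigma_t)^{-1/2}.\tag{5}$$

This is the Legendre transform of (3). Our first theorem shows that the prediction is exact, even when $\sigma$ is neither smooth nor strictly convex.

**THEOREM 1.1** (Flow of the surface tension). *Assume* (A), *and let* $\lambda=\lambda_L$ *satisfy* $\lambda^2\log L\to2\pi t\in(0,\infty)$. *Then for every* $y\in\mathbb R^2$,

$$-L^{-2}\log Z_L^y[\lambda\eta]\to\sigma_t(y)\qquad\text{in probability},$$

*where* $\sigma_t=u(t,\cdot)^*$ *and* $u$ *is the solution of* (3) *with* $\Phi=\sigma^*$.

At fixed disorder strength, only the growth of $V$ survives in the limit.

**THEOREM 1.2** (Divergence of the gradients). *Assume* (B), *fix* $\lambda>0$, *and put* $\tau=\lambda^2\log L/2\pi$. *Let* $u$ *be the solution of* (3) *with* $\Phi(x)=(|x_1|^p+|x_2|^p)/p$. *Then*

$$\frac{\log Z_L^0[\lambda\eta]}{L^2\tau^{p/2}}\to u(1,0)>0\qquad\text{in probability}.$$

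*Moreover, there is a centered law* $\nu\neq\delta_0$ *on* $\mathbb R^2$, *depending only on* $q$, *such that*

$$L^{-2}\sum_{i\in\Lambda^\circ}\delta_{\tau^{-(p-1)/2}\nabla\varphi_i}\to\nu$$

*weakly, in probability under* $\mathbb P(d\eta)\,\mu_L^0[\lambda\eta](d\varphi)$.

The law $\nu$ is identified in Section 2.5.

*Optimal matching.* The divergence equation also describes the transport of mass. Let $z_1,\dots,z_n,z_1',\dots,z_n'$ be independent and uniform in $[0,1]^2$. For $p\ge1$ set

$$C_{n,p}=\min_\pi\frac1n\sum_{i=1}^n|z_i-z'_{\pi(i)}|^p,$$

the minimum being over permutations. Ajtai, Komlós and Tusnády [1] showed that $C_{n,p}$ is of order $(\log n/n)^{p/2}$. Whether the ratio converges is a long-standing question; see [20].

For $p=2$, the limit $1/2\pi$ was predicted in [8] by linearization and proved by Ambrosio, Stra and Trevisan [4]. For other $p>1$, Ambrosio, Vitillaro and Trevisan [5] reduced the problem to the energy of a nonlinear Poisson equation. To our knowledge, convergence was not known for any $p\ne2$, including the classical case $p=1$.

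**THEOREM 1.3** (The matching constant). *For every* $p\ge1$,

$$\Big(\frac{2\pi n}{\log n}\Big)^{p/2}C_{n,p}\to c_p\qquad\text{in }L^1.$$

*Here* $c_p=\lim_{r\to\infty}r^p/U(r)\in(0,\infty)$, *where* $U$ *is the convex solution of*

$$U'U''=r\,(pU-rU')^2,\qquad U(0)=1,\quad U'(0)=0.\tag{6}$$

REMARK. For $p=2$ we have $U=1+r^2$ and $c_2=1$, in agreement with [4]. Using the optimal quadratic flow for other exponents would give the constant $\Gamma(1+p/2)$. We show in Section 2.7 that $c_p<\Gamma(1+p/2)$ for all $p\neq2$. Numerical integration of (6) gives $c_1\approx0.85$, while $\Gamma(3/2)\approx0.886$.

The proofs treat the logarithm of the length scale as a time. Seen from a typical point, the field becomes a white noise indexed by time and direction. Gradients and divergence-free fields become two complementary spaces of stochastic integrals, and every element of either space can be realized in finite volume. This gives upper and lower bounds, which coincide by martingale representation and convex duality. We obtain no rate of convergence.

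Several ingredients have precedents. Logarithmic time appears in other critical problems in [9, 13, 19]. Modulating fast oscillations by slower ones is the device of reiterated homogenization [2] and of Bourgain's transference of martingales [7]. The link between Monge–Ampère equations and stochastic control is classical [17].

## 2. Proof of Theorems 1.1, 1.2 and 1.3.

### 2.1. *The limiting divergence equation.*

Write $e=(\cos\theta,\sin\theta)$ and $v^\perp=(-v_2,v_1)$, and let $\oint$ denote the average over $\theta$. Put

$$\mathcal P=\Big\{ce+\beta e^\perp:\ c\in\mathbb R,\ \beta\in L^2(S^1),\ \oint\beta=0\Big\},\qquad\mathcal S=\{\kappa^\perp:\kappa\in\mathcal P\}.$$

These spaces are orthogonal complements in $L^2(S^1;\mathbb R^2)$.

Let $\omega$ be white noise on $[0,t]\times S^1$ with intensity $ds\,d\theta/2\pi$, with its natural filtration in $s$ and with expectation $E$. Write $\omega_I(h)=\int_{I\times S^1}h\,d\omega$. The vector $\xi=\omega_{[0,t]}(e)$ is Gaussian with covariance $t/2$ times the identity.

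**DEFINITION 2.1.** An *elementary gradient* is a finite sum

$$Y=\sum_jF_j\,\omega_{I_j}(\kappa_j).\tag{7}$$

Here $I_j\subset(0,t)$ is a closed interval and $\kappa_j\in\mathcal P$ is smooth. Each $F_j$ is a smooth function, bounded with all its derivatives, of finitely many variables $\omega_I(h)$, where $h$ is smooth and $I\subset(0,\min I_j)$ is a closed interval. We write $\mathcal G$ for the space of elementary gradients and $\mathcal G_q$ for its closure in $L^q$.

For convex $\Phi$ of polynomial growth define

$$u(t,x)=\inf_{Y\in\mathcal G}E\,\Phi(x+\xi+Y^\perp).\tag{8}$$

**PROPOSITION 2.2** (Duality). *If* $|\Phi(x)|\le C(1+|x|^p)$ *with* $1<p<\infty$, *then*

$$u(t,x)=\max_{y\in\mathbb R^2,\ Y\in\mathcal G_q}E\big[x\cdot y+\xi\cdot Y-\Phi^*(y+Y)\big].\tag{9}$$

*If* $\Phi$ *is even and* $x=0$, *the maximum is attained with* $y=0$.

PROOF. By martingale representation, every element of $L^q(\Omega;\mathbb R^2)$ is a constant plus $\int\kappa_s\,d\omega$, with $\kappa_s$ predictable and valued in $L^2(S^1;\mathbb R^2)$. By the Burkholder–Davis–Gundy inequalities, the $L^q$ norm of the integral is equivalent to that of $(\int\oint|\kappa_s|^2ds)^{1/2}$.

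Hence projecting $\kappa_s$ onto $\mathcal P$ or $\mathcal S$ is a bounded operation. Simple integrands with smooth cylindrical coefficients are dense, so $\mathcal G_q$ consists of all such integrals with $\mathcal P$-valued integrand. It follows that $L^q$ is the direct sum of the constants, $\mathcal G_q$ and the rotated space $\{Y^\perp:Y\in\mathcal G_q\}$. By the Itô isometry, the annihilator in $L^q$ of $\{Y^\perp:Y\in\mathcal G\}$ is $\mathbb R^2+\mathcal G_q$.

The functional $X\mapsto E\Phi(X)$ is convex and continuous on $L^p$, with conjugate $E\Phi^*$. The infimum (8) is at least $\Phi(x)$, by Jensen's inequality. Fenchel–Rockafellar duality now gives (9). For the last assertion, average a maximizer $(y,Y(\omega))$ with $(-y,-Y(-\omega))$. □

**PROPOSITION 2.3.** *The function* (8) *is the solution of* (3). *For positive definite* $A$ *with* $\det A=1$ *and a standard Gaussian vector* $N$,

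$$u(t+s,x)\le E\,u\big(t,x+\sqrt{s/2}\,A^{1/2}N\big).\tag{10}$$

PROOF. For positive definite $M$ we have $\oint(e\cdot Me)^{-1}=(\det M)^{-1/2}$. Therefore

$$\kappa_M:=\frac{\sqrt{\det M}}{e\cdot Me}\,e\in e+\mathcal S.$$

Differentiating the same identity in $M$ gives $\oint\kappa_M\otimes\kappa_M=\frac12\sqrt{\det M}\,M^{-1}$. Also,

$$M\kappa_M=\sqrt{\det M}\,\Big(e+\tfrac12\,\partial_\theta\log(e\cdot Me)\,e^\perp\Big)\in\mathcal P.$$

Thus $\kappa_M$ minimizes $\oint\kappa\cdot M\kappa$ over $e+\mathcal S$, and

$$\oint\kappa\cdot M\kappa\ge\sqrt{\det M}\qquad(\kappa\in e+\mathcal S).\tag{11}$$

By continuity, (11) also holds for semidefinite $M$.

Let $w$ be a subsolution. Mollify it in space and forward in time. The result $w_\varepsilon$ is smooth and convex, has derivatives of polynomial growth, and satisfies $\partial_tw_\varepsilon\le\frac12\sqrt{\det D^2w_\varepsilon}$. Let $X_s$ be the martingale with terminal value $x+\xi+Y^\perp$, where $Y\in\mathcal G$. By Itô's formula and (11), $w_\varepsilon(t-s,X_s)$ is a submartingale. Letting $\varepsilon\to0$ gives $w(t,x)\le E\Phi(X_t)$. Hence $w\le u$.

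It remains to show that $u$ is a subsolution. It is convex in $x$, and $\Phi(x)\le u(t,x)\le E\Phi(x+\xi)$. It is therefore locally Lipschitz in $x$, with polynomially growing constants. It is nondecreasing in $t$ by Jensen's inequality.

By density, the infimum (8) may be taken over all bounded predictable integrands in $e+\mathcal S$. Use $\kappa_{A^{-1}}$ on $[0,s]$. Divide a large ball into finitely many sets, on each of which a single integrand is nearly optimal for $u(t,\cdot)$. Continue with the integrand of the set containing $X_s$, or with $e$ if $X_s$ lies outside the ball. This proves (10).

Inequality (10) gives continuity in $t$. Integrating it against a nonnegative test function and letting $s\to0$ gives (4).

Finally, suppose that $u$ is $C^2$ near a point where $\partial_tu<\frac12\sqrt{\det D^2u}$. Then $D^2u$ is positive definite there, and adding a small bump to $u$ gives a larger subsolution. This is impossible. □

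### 2.2. *Realization in finite volume.*

Divide $Q=[0,1]^2$ into $L^2$ equal square cells, and let $\bar f$ denote the cell average of a function $f$. Let $\lambda^2\log L\to2\pi t$. In this subsection $\|\cdot\|_m$ is the norm of $L^m(\mathbb P)$.

**DEFINITION 2.4.** A *noise of strength* $t$ is a sequence of random functions $\zeta=\zeta_L$, constant on cells and zero outside $Q$, with the following two properties.

(N1) For all $m$ and all $f$, $\ \|\int f\zeta\|_m\le C_m\lambda\|\bar f\|_{L^2(Q)}$.

(N2) If $\|f_L\|_{L^1(Q)}$ and $L^{-1}\|\bar f_L\|_\infty$ are bounded and $\lambda^2\|\bar f_L\|_{L^2(Q)}^2\to v$, then $\int f_L\zeta$ converges in law to $N(0,v)$.

The continuous vector field

$$\xi_L(z)=\int\frac{v}{2\pi|v|^2}\,\zeta(z+v)\,dv$$

solves the divergence equation $-\operatorname{div}\xi_L=\zeta$.

**PROPOSITION 2.5.** *Let* $\zeta$ *be a noise of strength* $t$, *and let* $Y\in\mathcal G$. *There are random* $\psi_L\in C_c^\infty((0,1)^2)$ *and* $\delta>0$ *such that, for every* $m$:

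(i) $\|\xi_L(z)\|_m+\|\nabla\psi_L(z)\|_m+L^{\delta-1}\|D^2\psi_L(z)\|_m\le C_m$ *for all* $z\in Q$;

(ii) *for fixed* $k$, $\ \sup_{|z-z'|\le k/L}\|\xi_L(z)-\xi_L(z')\|_m\to0$;

(iii) *for continuous* $\Psi$ *of polynomial growth,* $\int_Q\Psi(\xi_L,\nabla\psi_L)\to E\,\Psi(\xi,Y)$ *in* $L^2(\mathbb P)$.

PROOF. The cell average of the kernel of $\xi_L$ has squared $L^2$ norm $O(\log L)$. The difference of the averaged kernels at $z$ and $z'$ in (ii) has $L^2$ norm $O_k(1)$. So (N1) gives (ii) and the first bound in (i).

Put $r_s=L^{-s/t}$. For $I=[a,b]\subset(0,t)$, let $\gamma_I$ be smooth, equal to $1$ on $[r_b,r_a]$ and to $0$ outside $[r_b/2,2r_a]$, with $|\gamma_I^{(j)}(r)|\le C_jr^{-j}$. In polar coordinates $v=(r,\theta)$ define

$$G_{I,h}(z)=\int\frac{\gamma_I(r)h(\theta)}{2\pi r}\,\zeta(z+v)\,dv.$$

By (N1), $\|D^jG_{I,h}(z)\|_m\le Cr_b^{-j}$.

For $z$ in the interior of $Q$, the vector $\xi_L(z)$ and any finite family of the $G_{I,h}(z)$ converge jointly in law to $\xi$ and the $\omega_I(h)$. To see this, apply (N2) to linear combinations, using

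$$\lambda^2\int\frac{\gamma_Ih}{2\pi r}\,\frac{\gamma_{I'}h'}{2\pi r}\,dv\to|I\cap I'|\oint hh'.$$

The kernel of $\xi_L$, restricted to $1/L<r<1$, corresponds to $I=[0,t]$ and $h=e$. Cell averaging and the remaining values of $r$ change the kernels by $O(1)$ in $L^2$, which is negligible because $\lambda\to0$. Kernels centered at two distinct points have bounded scalar products. The limits at distinct points are therefore independent.

For smooth $\kappa=ce+\beta e^\perp\in\mathcal P$, choose a periodic $f$ with $f'=\beta$. Set

$$P(v)=\frac1{2\pi}\Big(\gamma_I(r)f(\theta)-c\int_r^\infty\gamma_I(\rho)\frac{d\rho}{\rho}\Big),\qquad\psi_{I,\kappa}(z)=-\int P(v)\,\zeta(z+v)\,dv.$$

Then $2\pi\nabla P=\gamma_I\kappa/r+\gamma_I'fe$, and the last term is bounded in $L^2(\mathbb R^2)$. Moreover, $\|P\|_{L^2}\le Cr_a$ and $\|D^2P\|_{L^2}\le C/r_b$. Hence, uniformly in $z$,

$$\|\psi_{I,\kappa}\|_m\le Cr_a,\qquad\|\nabla\psi_{I,\kappa}-G_{I,\kappa}\|_m\le C\lambda,\qquad\|D^2\psi_{I,\kappa}\|_m\le C/r_b.$$

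Write $Y$ as in (7). Let $F_j(z)$ be obtained from $F_j$ by replacing each argument $\omega_I(h)$ with $G_{I,h}(z)$. Put

$$\psi_L(z)=\vartheta_L(z)\sum_jF_j(z)\,\psi_{I_j,\kappa_j}(z).$$

Here $\vartheta_L$ is a cutoff that vanishes near $\partial Q$ and equals $1$ at distance at least $1/\log L$ from $\partial Q$. Its derivatives are bounded by powers of $\log L$.

Let $I_j=[a_j,b_j]$. The intervals entering $F_j$ end at or before some $b'<a_j$. Hence

$$\|\psi_{I_j,\kappa_j}\nabla F_j\|_m\le Cr_{a_j}/r_{b'}\to0.$$

The term containing $\nabla\vartheta_L$ also tends to zero. Thus $\nabla\psi_L-\vartheta_L\sum_jF_jG_{I_j,\kappa_j}\to0$ in every $L^m$, uniformly in $z$. The same estimates give the rest of (i), since every $b_j<t$.

Consequently $(\xi_L(z),\nabla\psi_L(z))$ converges in law to $(\xi,Y)$, with independent limits at distinct interior points. By (i) and dominated convergence, the first two moments of the integral in (iii) converge to $E\Psi$ and $(E\Psi)^2$. □

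**COROLLARY 2.6** (Lattice form). *Let* $\lambda^2\log L\to2\pi t$, $x\in\mathbb R^2$ *and* $Y\in\mathcal G$. *There are random* $X:\Lambda^\circ\to\mathbb R^2$ *and* $\psi:\Lambda\to\mathbb R$, *with* $\psi=0$ *on* $\partial\Lambda$, *such that*

$$\lambda\sum_i\eta_i\chi_i=\sum_{i\in\Lambda^\circ}X_i\cdot\nabla\chi_i\qquad\text{whenever }\chi=0\text{ on }\partial\Lambda.\tag{12}$$

*All moments of* $X_i$ *and* $\nabla\psi_i$ *are uniformly bounded. Their differences between sites at bounded distance tend to zero in every* $L^m$, *uniformly. For continuous* $\Psi$ *of polynomial growth, in probability,*

$$L^{-2}\sum\Psi(X_i)\to E\Psi(x+\xi+Y^\perp),\qquad L^{-2}\sum\Psi(\nabla\psi_i)\to E\Psi(Y),\qquad\lambda L^{-2}\sum\eta_i\psi_i\to E\,\xi\cdot Y.$$

PROOF.Ate first define $\zeta=\lambda L\eta_i$ on the cell $(i+[0,1)^2)/L$, using extra i.i.d. variables at the boundary sites. Then (N1) follows from the Marcinkiewicz–Zygmund inequality, and (N2) from Lyapunov's central limit theorem.

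Put $\psi_i=L\psi_L(i/L)$. Let the two components of $X_i$ be the mean normal components of $x+\xi_L+(\nabla\psi_L)^\perp$ on the right and top sides of the cell of $i$. The divergence theorem in each cell and summation by parts give (12).

The other assertions follow from Proposition 2.5. For the last limit, apply (12) to the flow built from $\xi_L$ alone. □

### 2.3. *The model without disorder.*

Assume (A). The estimates of this subsection are of a standard type (compare [16]).

For a box $B=a+\{0,\dots,k\}^2$, put $B^\circ=a+\{0,\dots,k-1\}^2$ and

$$H_B(\varphi)=\sum_{i\in B^\circ}V(\nabla\varphi_i),\qquad\|F\|_B^q=k^{-2}\sum_{i\in B^\circ}|F_i|^q.$$

Let $y_B(g)$ be the mean of $\nabla g$ over $B^\circ$. It depends only on the values of $g$ on $\partial B$. Let $e^{-k^2f_B(g)}$ be the partition function of $H_B$ with boundary values $g$, and write $f_k(y)$ for $f_B(g)$ when $g$ is affine with slope $y$.

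Suppose that each site of a finite set $S$ is assigned its left or its lower neighbor $i^-$. A triangular change of variables gives, for $\varepsilon>0$,

$$\int\exp\Big(-\varepsilon\sum_{i\in S}|\varphi_i-\varphi_{i^-}|^q\Big)\prod_{i\in S}d\varphi_i=C_\varepsilon^{|S|}.\tag{13}$$

**LEMMA 2.7.** *With constants independent of* $k$,

$$c|y_B(g)|^q-C\le f_B(g)\le C(1+\|\nabla g\|_B^q),$$

$$|f_B(g)-f_B(g')|\le C(1+\|\nabla g\|_B+\|\nabla g'\|_B)^{q-1}\|\nabla g-\nabla g'\|_B.\tag{14}$$

*The Gibbs expectation of* $\|\nabla\varphi\|_B^q$ *with boundary values* $g$ *is at most* $C(1+\|\nabla g\|_B^q)$.

PROOF. The lower bound follows from (13) and $\|\nabla\varphi\|_B\ge|y_B(g)|$. For the upper bound, restrict the integral to $|\varphi_i-g_i|\le1/2$.

For small $c'>0$, these bounds and (13) show that the Gibbs expectation of $\exp(c'k^2\|\nabla\varphi\|_B^q)$ is at most $\exp(Ck^2(1+\|\nabla g\|_B^q))$. Jensen's inequality gives the last assertion.

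Again by Jensen's inequality, $k^2(f_B(g')-f_B(g))$ is at most the Gibbs expectation of $H_B(\varphi+g'-g)-H_B(\varphi)$. The bound on $V'$ and Hölder's inequality give (14). □

A *$k$-grid* consists of those boxes of a translate of the standard tiling by $k$-boxes that lie in $\Lambda$. Its *skeleton* is the set of interior sites of $\Lambda$ that are interior to none of these boxes. Its *rim* consists of the $O(kL)$ sites of $\Lambda^\circ$ that lie in no $B^\circ$.

Let $g$ satisfy $g_i=y\cdot i$ on $\partial\Lambda$. We use the following trial measure in the Gibbs variational principle. On the skeleton, the variables $\varphi_i-g_i$ are independent and uniform in $[0,1]$. Given the skeleton, each box carries its Gibbs measure without field.

The perturbation on the skeleton, extended by zero, has gradient of norm at most $Ck^{-1/q}$ in each box. Lemma 2.7 therefore gives

$$\begin{aligned}-\log Z_L^y[\lambda\eta]\le{}&k^2\sum_B\Big[f_k(y_B(g))+C(1+\|\nabla g\|_B)^{q-1}\big(\|\nabla g-y_B(g)\|_B+k^{-1/q}\big)\Big]\\&+C\sum_{i\in\mathrm{rim}}(1+|\nabla g_i|^q)-\lambda\sum_i\eta_ig_i+C_k\lambda\sum_i|\eta_i|\big(1+\|\nabla g\|_{B(i)}\big).\end{aligned}\tag{15}$$

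Here $B(i)$ is the box having $i$ in its interior, and this term is omitted on the skeleton.

Take $\lambda=0$ and $g$ affine, and let $L\to\infty$. We find that the limit (2) exists and that

$$\sigma(y)\le f_k(y)+Ck^{-1/q}(1+|y|)^{q-1}.\tag{16}$$

By Lemma 2.7, $\sigma$ is continuous and $c|y|^q-C\le\sigma(y)\le C(1+|y|^q)$.

Next take $g_i=y\cdot i+L\chi(i/L)$ with $\chi\in C_c^\infty((0,1)^2)$. Letting $L\to\infty$ and then $k\to\infty$ gives $\sigma(y)\le\int_Q\sigma(y+\nabla\chi)$. Thus $\sigma$ is quasiconvex, which for scalar fields implies convexity [11].

For the opposite bound we need to know that every configuration is nearly affine at some scale. Put

$$d_B(\varphi)=\inf\{\|\nabla g-y_B(\varphi)\|_B:\ g=\varphi\text{ on }\partial B\}.$$

**LEMMA 2.8.** *Given* $y,R,\varepsilon$ *and* $k_0$, *there is* $K$ *with the following property for all large* $L$. *For each* $\varphi$ *with boundary values* $y\cdot i$ *and* $\|\nabla\varphi\|_\Lambda\le R$, *there is a* $k$-*grid with* $k_0\le k\le K$ *such that*

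$$k^2L^{-2}\sum_Bd_B(\varphi)^q\le\varepsilon^q.\tag{17}$$

PROOF. Extend $\chi=\varphi-y\cdot i$ by zero to $\mathbb Z^2$. Write $\|F\|^q=L^{-2}\sum_{\mathbb Z^2}|F_i|^q$, so that $\|\nabla\chi\|\le R':=R+|y|$.

Let $k_j=k_0N^j$ and $\chi_0=\chi$. Let $\chi_j(i)$ be the mean of $\chi_{j-1}$ over $i+\{0,\dots,k_j-1\}^2$. The norms $\|\nabla\chi_j\|$ decrease, so for some $1\le j\le J$,

$$\|\nabla\chi_{j-1}\|^q-\|\nabla\chi_j\|^q\le R'^q/J.$$

Put $k=k_j$. For numbers $a_B\ge0$ indexed by all translates of the $k$-box, write $[a_B]^q=L^{-2}\sum_Ba_B^q$. Let $v_B$ be the mean of $\nabla\chi_{j-1}$ over $B^\circ$. Then $[\|\nabla\chi_{j-1}\|_B]=\|\nabla\chi_{j-1}\|$ and $[|v_B|]=\|\nabla\chi_j\|$.

By uniform convexity of $L^q$, a function is close to its conditional mean when their norms are close. Hence

$$\big[\|\nabla\chi_{j-1}-v_B\|_B\big]\le\varepsilon_J,$$

where $\varepsilon_J$ depends only on $J,R',q$ and tends to zero as $J\to\infty$. Also $\|\chi-\chi_{j-1}\|\le CR'k/N$. The Poincaré inequality now gives affine functions $A_B$ of slope $v_B$ such that

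$$\big[\|\chi-A_B\|_B\big]\le Ck(\varepsilon_J+R'/N).$$

Let $\vartheta_i=(1-\operatorname{dist}(i,\partial B)/\delta k)_+$, where $\delta N\ge1$, and put $g_B=A_B+\vartheta(\chi-A_B)$. Then $g_B=\chi$ on $\partial B$. Since we sum over all translates,

$$\big[\|\nabla g_B-v_B\|_B\big]\le CR'\delta^{1/q}+C(\varepsilon_J+R'/N)/\delta.$$

Moreover, $d_B(\varphi)\le2\|\nabla g_B-v_B\|_B$. Choose $\delta$ small and then $J,N$ large, so that $[d_B]\le\varepsilon$. One of the $k^2$ translates of the tiling then satisfies (17). □

### 2.4. *Proof of Theorem 1.1.*

Let $u$ be given by (8) with $\Phi=\sigma^*$. The function $y\mapsto\inf_{Y\in\mathcal G}E[\sigma(y+Y)-\xi\cdot Y]$ is finite and convex. By (9), its Legendre transform is $u(t,\cdot)$. Hence

$$\sigma_t(y)=\inf_{Y\in\mathcal G}E[\sigma(y+Y)-\xi\cdot Y].\tag{18}$$

All error terms below are understood in probability. Note that $\lambda\sum_i\eta_i\,y\cdot i=o(L^2)$, because $\lambda\to0$.

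*Upper bound.* Fix $Y\in\mathcal G$, take $\psi$ from Corollary 2.6, and insert $g_i=y\cdot i+\psi_i$ into (15). Let $L\to\infty$ and then $k\to\infty$. This gives

$$-L^{-2}\log Z_L^y[\lambda\eta]\le E[\sigma(y+Y)-\xi\cdot Y]+o(1).$$

By (18), the infimum of the expectation over $Y$ is $\sigma_t(y)$.

*Lower bound.* Fix $x$ and $Y$, and take $X$ from Corollary 2.6. Applying (12) to $\varphi-y\cdot i$ gives

$$Z_L^y[\lambda\eta]=e^{-L^2x\cdot y+o(L^2)}\widetilde Z,\qquad\widetilde Z=\int\exp\Big(-H_\Lambda(\varphi)+\sum_iX_i\cdot\nabla\varphi_i\Big)d\varphi.$$

With probability tending to one, $\sum|X_i|^p\le CL^2$. On this event $\widetilde Z\ge e^{-CL^2}$, and the exponent in the integrand is at most $L^2(C-c\|\nabla\varphi\|_\Lambda^q)$. By (13), there is a constant $R$ such that the configurations with $\|\nabla\varphi\|_\Lambda\le R$ contribute at least $\widetilde Z/2$.

Apply Lemma 2.8. The number of possible grids is bounded independently of $L$. It therefore suffices to estimate the contribution of those configurations that satisfy (17) for one given grid.

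For such configurations, the local constancy of $X$ and Hölder's inequality give

$$\sum_iX_i\cdot\nabla\varphi_i=k^2\sum_BX_B\cdot y_B(\varphi)+o(L^2),$$

where $X_B$ is the mean of $X$ over $B^\circ$. By (14), (16) and (17),

$$k^2\sum_Bf_B(\varphi)\ge k^2\sum_B\sigma(y_B(\varphi))-C_R(\varepsilon+k_0^{-1/q})L^2.$$

Both $f_B(\varphi)$ and $y_B(\varphi)$ depend only on the skeleton. By (13), the set of skeleton configurations that can occur has volume at most $\exp(2\varepsilon R^qL^2+C_\varepsilon L^2/k_0)$.

Integrate inside the boxes, and use $X_B\cdot y_B-\sigma(y_B)\le\sigma^*(X_B)$. Jensen's inequality then yields

$$L^{-2}\log\widetilde Z\le L^{-2}\sum_i\sigma^*(X_i)+C_R(\varepsilon+k_0^{-1/q})+C_\varepsilon/k_0+o(1).$$

Let $L\to\infty$, $k_0\to\infty$ and $\varepsilon\to0$, in this order. We obtain

$$-L^{-2}\log Z_L^y[\lambda\eta]\ge x\cdot y-E\sigma^*(x+\xi+Y^\perp)-o(1).$$

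The supremum over $x$ and $Y$ is $u(t,\cdot)^*(y)$. This proves Theorem 1.1.

### 2.5. *Proof of Theorem 1.2.*

Put $a=\tau^{(p-1)/2}$ and $\lambda'=\lambda/\sqrt\tau$. Then $a^q=\tau^{p/2}$ and $\lambda'^2\log L=2\pi$, so Corollary 2.6 applies to $\lambda'$ with $t=1$. We have $\Phi^*(y)=(|y_1|^q+|y_2|^q)/q$. For $\chi$ vanishing on $\partial\Lambda$, let

$$\mathcal I(\chi)=L^{-2}\Big(\sum_i\Phi^*(\nabla\chi_i)-\lambda'\sum_i\eta_i\chi_i\Big).$$

Write $u_0=u(1,0)$. By Proposition 2.2,

$$-u_0=\min_{Y\in\mathcal G_q}E[\Phi^*(Y)-\xi\cdot Y].$$

The minimizer $Y_*$ is unique by strict convexity. Let $\nu$ be its law. Testing with a small multiple of $\xi\in\mathcal G_q$ shows that $u_0>0$ and $Y_*\ne0$.

By (12), $\mathcal I\ge-L^{-2}\sum\Phi(X_i)$. On the other hand, $\mathcal I(\psi)\to E[\Phi^*(Y)-\xi\cdot Y]$. Optimizing both bounds gives $\min\mathcal I\to-u_0$ in probability. Identity (12) also gives $\mathcal I(\chi)\ge c\|\nabla\chi\|_\Lambda^q-C$ for all $\chi$, with probability tending to one.

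By (B), for every $\varepsilon>0$,

$$|H[\eta](a\chi)-L^2a^q\mathcal I(\chi)|\le L^2(\varepsilon a^q\|\nabla\chi\|_\Lambda^q+C_\varepsilon).$$

Restricting the partition function to $|\varphi_i-a\psi_i|\le1/2$ and optimizing over $Y$, we get $\log Z_L^0\ge L^2a^q(u_0-o(1))$.

In the other direction, with probability tending to one, every $\varphi$ satisfies

$$H[\eta](\varphi)\ge L^2a^q\big((1-C\varepsilon)\mathcal I(\varphi/a)-C\varepsilon\big)+\varepsilon\sum_i|\nabla\varphi_i|^q-C_\varepsilon L^2.$$

Since $a\to\infty$, integration with (13) gives the matching upper bound on $\log Z_L^0$. It also shows that, for every $\delta>0$, the Gibbs probability of $\{\mathcal I(\varphi/a)>-u_0+\delta\}$ tends to zero in probability.

Choose $Y\in\mathcal G$ close to $Y_*$ in $L^q$. With probability tending to one, $\varphi/a$ and $\psi$ are then both nearly minimizers of $\mathcal I$, with bounded gradient norms. By uniform convexity, $\|\nabla\varphi/a-\nabla\psi\|_\Lambda$ is smaller than any prescribed number, provided $\delta$ and $\|Y-Y_*\|_q$ are small enough. The empirical law of $\nabla\psi$ converges to the law of $Y$. Letting $Y\to Y_*$ proves Theorem 1.2.

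### 2.6. *Proof of Theorem 1.3.*

Let $u$ be given by (8) with $\Phi(x)=|x|^p$. We prove convergence to $c_p:=u(1,0)$, and evaluate this number in Section 2.7. In this subsection, $\|\cdot\|_m$ denotes the norm of $L^m(Q)$.

Put

$$\ell=\sqrt{\frac{\log n}{2\pi n}},\qquad L=\big\lfloor\sqrt n\,(\log n)^{-1/4}\big\rfloor.$$

Let $\rho$ and $\rho'$ be the densities obtained by spreading each sample point uniformly over its cell. Let $D=W_p(\rho,\rho')/\ell$, where $W_p$ is the Wasserstein distance. The quantity $C_{n,p}^{1/p}$ is the $W_p$ distance between the two empirical measures, and $1/L=o(\ell)$. It is therefore enough to show that $D$ has bounded moments and that $D^p\to c_p$ in probability.

Since $n/L^2\to\infty$, we have $\mathbb E\|\rho-1\|_2^2\to0$, and likewise for $\rho'$.

*The noise.* Let $\zeta=(\rho-\rho')/\ell$ and $\lambda^2=4\pi/\log n$. Then

$$\int f\zeta=\frac{\lambda}{\sqrt{2n}}\sum_{i=1}^n\big(\bar f(z_i)-\bar f(z_i')\big).$$

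Rosenthal's inequality and $\|\bar f\|_\infty\le L\|\bar f\|_2$ give (N1). Lindeberg's theorem gives (N2). Thus $\zeta$ is a noise of strength $1$. The functions $(\rho-1)/\ell$ and $(\rho'-1)/\ell$ also satisfy (N1).

We need a flow that does not leave $Q$. Let $\hat\xi=\nabla(-\Delta)^{-1}\zeta$, with Neumann boundary conditions. Then $\int_Q\hat\xi\cdot\nabla f=\int_Q\zeta f$ for all Lipschitz $f$.

By reflection, the Neumann Green function is a sum of four Green functions of the torus of side $2$. The kernels of $\hat\xi(z)$ and $\xi_L(z)$ therefore differ by at most $C/(|v|+\operatorname{dist}(z,\partial Q))$. By (N1),

$$\mathbb E\|\hat\xi-\xi_L\|_m^m\le C\lambda^m\int_Q\Big(\log\frac2{\operatorname{dist}(z,\partial Q)}\Big)^{m/2}dz\to0.$$

Similarly, the Neumann flows $\hat\xi_1,\hat\xi_2$ of $(\rho-1)/\ell$ and $(\rho'-1)/\ell$ satisfy $\mathbb E\|\hat\xi_j\|_m^m\le C_m$.

*Upper bound.* We use the Benamou–Brenier inequality ([3], Chapter 8; for $p=1$ it follows from Kantorovich duality). It says that if $\int J\cdot\nabla f=\int f(\rho_0-\rho_1)$ for all smooth $f$, then

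$$W_p(\rho_0,\rho_1)\le\int_0^1\Big(\int|J|^p\big((1-s)\rho_0+s\rho_1\big)^{1-p}\Big)^{1/p}ds.$$

Fix $Y\in\mathcal G$ and $\varepsilon\in(0,1)$, and put $X=\hat\xi+(\nabla\psi_L)^\perp$. Let $\rho_\varepsilon=(1-\varepsilon)\rho+\varepsilon$, and define $\rho_\varepsilon'$ in the same way. Apply the inequality to the three steps from $\rho$ to $\rho_\varepsilon$, from $\rho_\varepsilon$ to $\rho'_\varepsilon$, and from $\rho'_\varepsilon$ to $\rho'$. This gives

$$D\le\Big(\int_Q|X|^p\min(\rho_\varepsilon,\rho_\varepsilon')^{1-p}\Big)^{1/p}+p\varepsilon^{1/p}\big(\|\hat\xi_1\|_p+\|\hat\xi_2\|_p\big).$$

The weight in the integral is at most $\varepsilon^{1-p}$, so $D$ has bounded moments. The weight tends to $1$ in measure, so by Proposition 2.5 the integral converges in probability to $E|\xi+Y^\perp|^p$. Letting $\varepsilon\to0$ and optimizing over $Y$ gives $D^p\le c_p+o(1)$ in probability.

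*Lower bound for $p>1$.* Fix $Y\in\mathcal G$ and put $\alpha=\min(p-1,1/2)$. Let $[\,\cdot\,]_\alpha$ denote the Hölder seminorm. The Morrey interpolation inequality reads

$$[\nabla\psi_L]_\alpha\le C\|\nabla\psi_L\|_m^{1-\alpha-2/m}\|D^2\psi_L\|_m^{\alpha+2/m}.$$

Since $\ell=L^{-1+o(1)}$, Proposition 2.5(i) with $m$ large gives $\ell^\alpha[\nabla\psi_L]_\alpha\to0$ in probability.

Let $\pi$ be an optimal coupling of $\rho$ and $\rho'$. By Taylor's formula and Young's inequality,

$$\int_Q\xi_L\cdot\nabla\psi_L=\int\frac{\psi_L(z)-\psi_L(z')}{\ell}\,d\pi\le\frac{D^p}p+\frac1q\int_Q|\nabla\psi_L|^q\rho+\ell^\alpha[\nabla\psi_L]_\alpha D^{1+\alpha}.$$

Hence $D^p/p\ge E[\xi\cdot Y-|Y|^q/q]-o(1)$ in probability. By Proposition 2.2, applied to $|x|^p/p$, the supremum of the expectation over $Y$ is $c_p/p$.

*Lower bound for $p=1$.* Proposition 2.2, used with growth exponent $2$, gives $Y_*\in\mathcal G_2$ with $|Y_*|\le1$ and $E\,\xi\cdot Y_*=c_1$. Take $Y\in\mathcal G$ with $E|Y-Y_*|^2\le\delta$. We truncate $\psi_L$ to a function with Lipschitz constant close to one (compare [18]).

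Let $g=(|\nabla\psi_L|-1)_+$, and let $Mg$ be its Hardy–Littlewood maximal function on $\mathbb R^2$. Fix $\varepsilon\in(0,1/4)$. Join $z$ to $z'$ by two segments meeting in the disk of radius $\varepsilon|z-z'|$ about their midpoint, and average over the meeting point. Since $\int_{|v|\le r}g(z+v)|v|^{-1}dv\le CrMg(z)$, we obtain

$$|\psi_L(z)-\psi_L(z')|\le|z-z'|\big(1+2\varepsilon+C_\varepsilon Mg(z)+C_\varepsilon Mg(z')\big).$$

Thus $\psi_L$ is $(1+4\varepsilon)$-Lipschitz outside $T=\{C_\varepsilon Mg>\varepsilon\}$. The maximal inequality and Proposition 2.5 give

$$|T|\le C_\varepsilon'\int g^2\le C_\varepsilon'\delta+o(1).$$

Let $\tilde\psi$ be a $(1+4\varepsilon)$-Lipschitz extension of $\psi_L|_{T^c}$. Its gradient equals $\nabla\psi_L$ almost everywhere outside $T$. Therefore

$$(1+4\varepsilon)D\ge\int_Q\hat\xi\cdot\nabla\tilde\psi\ge\int_Q\hat\xi\cdot\nabla\psi_L-|T|^{1/4}\|\hat\xi\|_4\big(\|\nabla\psi_L\|_2+2\big).$$

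The first term on the right converges in probability to $E\,\xi\cdot Y$. The two norms converge to those of $\xi$ and $Y$. Letting $\delta\to0$ and then $\varepsilon\to0$ gives $D\ge c_1-o(1)$ in probability.

### 2.7. *Computation of the matching constant.*

The next proposition completes the proof of Theorem 1.3.

**PROPOSITION 2.9.** *For* $p\ge1$, *equation* (6) *has a unique convex solution* $U$ *on* $[0,\infty)$, *and* $U(r)/r^p$ *decreases to some* $b>0$. *The solution of* (3) *with* $\Phi(x)=|x|^p$ *is*

$$u(t,x)=b^{-1}t^{p/2}\,U(|x|/\sqrt t).\tag{19}$$

*Thus* $c_p=1/b$. *Moreover,* $c_p<\Gamma(1+p/2)$ *unless* $p=2$.

PROOF. Put $m=U'/r$ and $Z=pU-rU'$. For convex $U$, equation (6) is equivalent to

$$m(r)=\Big(2\int_0^1sZ(rs)^2\,ds\Big)^{1/2},\qquad Z(r)=p+p\int_0^rs\,m(s)\,ds-r^2m(r).$$

On a short interval this is a contraction for continuous $m$ near the constant $p$. Since $U''=Z^2/m\to p=m(0)$ as $r\to0$, the function $U(|x|)$ is $C^2$ at the origin.

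The inequality $Z'=(p-1)U'-r^2Z^2/U'\ge-r^2Z^2/U'$ shows that $Z$ never vanishes. Hence $U/r^p$ decreases and $0<U'\le pU/r$. The solution therefore extends to all $r$.

Let $j=Z/U$, so that $(\log(U/r^p))'=-j/r$. By (6), $r^2j^2\le pU''/U$. Furthermore,

$$\int_1^R\frac{U''}U\,dr=\Big[\frac{U'}U\Big]_1^R+\int_1^R\Big(\frac{U'}U\Big)^2dr\le p+p^2.$$

The Cauchy–Schwarz inequality gives $\int_1^\infty j\,dr/r<\infty$, so $b>0$.

Let $w$ be the right side of (19). It is convex in $x$, is continuous up to $t=0$, and solves (3) classically. Hence $w\le u$.

For the converse, fix $T$ and put $g=(1+\varepsilon)w+\varepsilon(1+t)$. Since $w\ge|x|^p$ and $u\le(|x|+C_T)^p$ for $t\le T$, the function $u-g$ attains its maximum on $[0,T]\times\mathbb R^2$. If this maximum were positive, it would occur at a point with $t>0$. At that point, (10) and Taylor's formula would give $\partial_tg\le\frac14\operatorname{tr}(AD^2g)$ for every admissible $A$. This contradicts $\partial_tg=\frac12\sqrt{\det D^2g}+\varepsilon$. Letting $\varepsilon\to0$ gives $u\le w$.

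Finally, let $h(t,x)=E|x+\sqrt{t/2}\,N|^p$. Then $u\le h$ and $h(1,0)=\Gamma(1+p/2)$. By (10),

$$u(2,0)\le E\,u(1,N/\sqrt2)\le E\,h(1,N/\sqrt2)=h(2,0).$$

If $c_p=\Gamma(1+p/2)$, scaling forces equality throughout, and hence $u=h$. Then $\frac14\Delta h=\frac12\sqrt{\det D^2h}$, so $D^2h$ is everywhere a multiple of the identity. Thus $h$ is quadratic in $x$, and $p=2$. □
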